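\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\dist}[1]{\langle #1\rangle}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\begin{center}
{\bf\Large Renormalization Group Reduction of the Henon Map to All Orders and the Growth Rate of the Nonlinear Tune Shift}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The renormalization group reduction of the thin-sextupole transfer map is carried to all orders, for horizontal motion (the Henon map, $d=1$) and for coupled transverse motion ($d=2$). The growth of the resulting tune-shift series is determined up to a constant factor. For each large $k$, and for all tunes outside a set of arbitrarily small measure, the $k$th root of the $k$th coefficient lies between two constant multiples of $(k/\log k)^{d+1}$. The same law holds for the Birkhoff invariants. For almost all tunes the series therefore has Gevrey order exactly two in one degree of freedom and exactly three in two. The lower bound follows from the poles of the coefficients at high-order resonances, whose strengths are estimated for the actual sextupole potential.
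\end{abstract}

\section{Introduction and Basic Equations}

The dependence of the betatron tunes on amplitude decides which resonances a particle meets in a storage ring. It is usually computed as a power series in the amplitude. To use such a series one must know how fast its coefficients grow, since this fixes both the useful order of the calculation and the size of the smallest term.

One way to generate the series is the renormalization group (RG) method \cite{CGO}, which Goto and Nozaki \cite{GN} adapted to symplectic maps. Tzenov and Davidson \cite{TD} reduced the Henon map \cite{Henon} in this way to fourth order in the perturbation, obtaining two tune-shift coefficients, and treated the third-order resonance separately. Resonant island chains were studied further in \cite{MGN}. The method is closely related to normal form theory \cite{DeVille}, and exponentially accurate reductions near a resonant fixed point are available \cite{GV}.

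For tunes with Diophantine exponent $\tau$, the usual normal form estimates \cite{BMT,SGC} bound the $k$th root of the $k$th tune-shift coefficient by $Ck^{2(\tau+1)}$. Efthymiopoulos, Giorgilli and Contopoulos \cite{EGC} argued that small divisors accumulate only at every second order, which halves the exponent. Related Gevrey estimates hold near invariant tori \cite{Popov}. For the quadratic map, Servizi, Turchetti, Benettin and Giorgilli \cite{STBG} gave numerical and analytical evidence that successive resonances govern the growth; see also \cite{BGSTT,GvS}. The proofs of divergence of Birkhoff normal forms in \cite{Gong,Krikorian,Fayad}, like the dichotomy of \cite{PM}, concern generic or specially constructed systems. To our knowledge, the rate of growth has not been determined for a given polynomial map with an elliptic fixed point.

The present paper determines this rate for the sextupole map in one and two degrees of freedom. The equations and the main result are stated in the rest of this section, and the upper bound is derived in section 2. In section 3 we compute the leading singularity of the coefficients at a resonance of arbitrary order, and in section 4 we estimate its strength. The lower bound is proved in section 5.

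With phase advances $\omega_\alpha=2\pi\nu_\alpha$, $\alpha=1,\dots,d$, the one-turn map is
\begin{equation}
\begin{aligned}
X^\alpha_{n+1}&=X^\alpha_n\cos\omega_\alpha+\bigl[P^\alpha_n-{\cal S}\,\partial_\alpha V(X_n)\bigr]\sin\omega_\alpha,\\
P^\alpha_{n+1}&=-X^\alpha_n\sin\omega_\alpha+\bigl[P^\alpha_n-{\cal S}\,\partial_\alpha V(X_n)\bigr]\cos\omega_\alpha .
\end{aligned}
\end{equation}
For $d=1$ the potential is $V=X^3/3$. For $d=2$ we write $(X^1,X^2)=(X,Z)$ and take $V=X^3/3-\beta XZ^2$, where $\beta>0$ is the fixed ratio of the beta functions at the sextupole. A rescaling makes ${\cal S}=1$. Eliminating $P^\alpha_n=(X^\alpha_n\cos\omega_\alpha-X^\alpha_{n-1})/\sin\omega_\alpha$ gives
\begin{equation}\label{diff}
X^\alpha_{n+1}-2X^\alpha_n\cos\omega_\alpha+X^\alpha_{n-1}=-\sin\omega_\alpha\,\partial_\alpha V(X_n).
\end{equation}

We write $|j|=\sum_\alpha|j_\alpha|$ for integer vectors and use the maximum norm for all other vectors. The unit vectors are $e_\alpha$, and $\dist{x}$ is the distance from $x\in\mathbb C$ to $2\pi\Z$. The normalized Lebesgue measure on the torus of tunes is $\mu$. Positive constants $c,C$ may depend on $\beta$ and may change from line to line.

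The renormalized solution has the form
\begin{equation}
X_n=u(\theta+n\Omega),\qquad u(\theta)=\sum_{j\in\Z^d}u_je^{ij\cdot\theta},\qquad \Omega=\omega+w,
\end{equation}
where $u_{-j}=u_j$ and the fundamental amplitudes $u^\alpha_{\pm e_\alpha}=a_\alpha$ are prescribed. Equation \eqref{diff} becomes
\begin{equation}\label{four}
D_\alpha(j\cdot\Omega)\,u^\alpha_j+[\partial_\alpha V(u)]_j=0,\qquad
D_\alpha(x)=\frac{2\cos x-2\cos\omega_\alpha}{\sin\omega_\alpha},
\end{equation}
where $[\,\cdot\,]_j$ denotes a Fourier coefficient.

For nonresonant $\omega$, these equations have a unique solution in formal powers of $a$ with $u=w=0$ at $a=0$. At each degree, the equations with $j\ne\pm e_\alpha$ determine $u^\alpha_j$. The equation with $j=e_\alpha$, divided by $a_\alpha$, determines $w_\alpha$, since $D_\alpha(\omega_\alpha+w_\alpha)=-2w_\alpha+\cdots$. The division is possible because changing the sign of $a_\gamma$ multiplies $u_j$ by $(-1)^{j_\gamma}$. The same symmetry shows that $w$ is a series in $J_\alpha=a_\alpha^2$. By induction, $u_j=O(|a|^{|j|})$.

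Expansion in $a$ at fixed $n$ reproduces the naive perturbation series with its secular terms. The coefficient $\widetilde A_\alpha(n)$ of $e^{in\omega_\alpha}$ in $X^\alpha_n$ obeys, to all orders, the symplectic RG map
\begin{equation}\label{rg}
\widetilde A_\alpha(n+1)=\widetilde A_\alpha(n)\,e^{iw_\alpha(J)},\qquad w(J)=\sum_{k\ge1}b_k(J).
\end{equation}
Here $J_\alpha=|\widetilde A_\alpha|^2$, and $b_k$ is a vector of homogeneous polynomials of degree $k$. For $d=1$, the terms $b_1$ and $b_2$ correspond to the coefficients ${\cal F}$ and ${\cal D}$ of \cite{TD}. Writing $b_1=TJ$, we find from \eqref{four} that
\begin{equation}\label{twist}
\begin{aligned}
T_{11}&=-\frac{1+4\cos\omega_1}{2(1+2\cos\omega_1)}\cot\frac{\omega_1}2,\\
T_{21}&=\beta\cot\frac{\omega_1}2-\frac{2\beta^2}{D_2(\omega_2+\omega_1)}-\frac{2\beta^2}{D_2(\omega_2-\omega_1)} .
\end{aligned}
\end{equation}

The amplitude may also be measured canonically. The action $(2\pi)^{-1}\oint P\cdot dX$ along the angle $\theta_\alpha$, averaged over the torus, equals $2I_\alpha$, where
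\begin{equation}\label{action}
I_\alpha=\frac12\sum_{\gamma,j}j_\alpha\frac{\sin (j\cdot\Omega)}{\sin\omega_\gamma}\,(u^\gamma_j)^2=J_\alpha+\cdots .
\end{equation}
In this variable $w=\sum_k\widehat b_k(I)$. By uniqueness of the formal solution, this is the frequency shift of the Birkhoff normal form, so the $\widehat b_k$ are the Birkhoff invariants. We put $\|b_k\|=\max_{|J|\le1}|b_k(J)|$, with $J$ complex.

\begin{theorem}
Let $d=1$ or $d=2$, and let $\beta>0$. The following statements hold for $b_k$ and also for $\widehat b_k$.

{\rm(a)} For every $\eta>0$ there are $C$ and $k_0$ such that, for each $k\ge k_0$,
\begin{equation}\label{main}
\frac1C\Bigl(\frac{k}{\log k}\Bigr)^{d+1}\le\|b_k\|^{1/k}\le C\Bigl(\frac{k}{\log k}\Bigr)^{d+1}
\end{equation}
for all tunes outside a set of measure less than $\eta$.

{\rm(b)} For almost all tunes, $\displaystyle\limsup_{k\to\infty}\frac{\log\|b_k\|}{k\log k}=d+1$.

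{\rm(c)} If $\dist{r\cdot\omega}\ge c|r|^{-\tau}$ for all integer vectors $r\ne0$, then $\|b_k\|^{1/k}\le C(k/\log k)^{\tau+1}$ for all $k\ge2$, with $C$ depending on $c$ and $\tau$.
\end{theorem}

\section{The Renormalized Solution to Arbitrary Order}

For $N\ge2$, keep only the unknowns and equations with $|j|\le N$ in \eqref{four} and \eqref{action}. Denote the resulting coefficients by $b_k^N$ and $\widehat b_k^N$. They are rational functions of the $e^{i\omega_\alpha}$, and are holomorphic at every complex $\omega$ where
\begin{equation}
K_N(\omega)=\max\Bigl\{1,\ \max_{0<|r|\le N+1}\dist{r\cdot\omega}^{-1}\Bigr\}
\end{equation}
is finite. The discarded harmonics are $O(|a|^{N+1})$, so $b_k^N=b_k$ and $\widehat b_k^N=\widehat b_k$ for $N\ge2k$. We put $\Gamma=K_2$. From now on, every assertion about $b_k$ is also made for $\widehat b_k$, and we indicate where the proofs differ.

\begin{lemma}\label{upper}
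Let $2\le N'<N$, $|\Im\omega|\le1/N$ and $K_N<\infty$. Then, for $k\ge1$,
\begin{equation}
\|b_k^N\|\le(C\Gamma^4NK_N)^k,\qquad
\|b_k^N-b_k^{N'}\|\le(C\Gamma^4NK_N)^k\,N^{-N'/2}.
\end{equation}
\end{lemma}

\begin{proof}
Write $K=K_N\ge\Gamma$ and set
\[
\rho^2=\frac{c_1}{\Gamma^3K},\qquad \sigma=\frac{c_2}{NK},\qquad J_*=\frac{c_3\rho^2}{N\Gamma},
\]
with small constants $c_1,c_2,c_3$ chosen in that order. At first we regard $|a|\le\rho$ and $|w|\le\sigma$ as independent parameters.

Call a harmonic $j$ \emph{near} if $\dist{j\cdot\omega\pm\omega_\gamma}<1/(3\Gamma)$ for some sign and some $\gamma$, and \emph{far} otherwise. The sum of two near harmonics is far. Otherwise a signed sum $r$ of three unit vectors would satisfy $\dist{r\cdot\omega}<1/\Gamma$, contrary to the definition of $\Gamma$. This is our form of the observation of \cite{EGC}.

We have $|D_\alpha(x)|\ge c\dist{x+\omega_\alpha}\dist{x-\omega_\alpha}$, and one of these two factors is at least $1/(2\Gamma)$. Also $|j\cdot w|\le c_2/K$. Hence
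\[
|D_\alpha(j\cdot\Omega)|^{-1}\le C\Gamma K\quad(j\ne\pm e_\alpha),\qquad
|D_\alpha(j\cdot\Omega)|^{-1}\le C\Gamma^2\quad(j\text{ far}).
\]

Split $u=u^\circ+u'+u''$ into its fundamental, remaining near, and far parts. Write $\nabla V(u)=B(u,u)$ with $B$ symmetric and bilinear, and let $\Pi',\Pi''$ be the projections onto the last two parts. The nonfundamental equations are
\[
u''=-D^{-1}\Pi''B(u,u),\qquad
u'=-D^{-1}\Pi'\bigl[2B(u^\circ+u',u'')+B(u'',u'')\bigr].
\]
Use the sum of the moduli of the Fourier coefficients as norm, and consider the set $\|u'\|\le\rho$, $\|u''\|\le A\Gamma^2\rho^2$. If $A\sqrt{c_1}\le1$, the second radius is at most $\rho$. Relative to these two radii, the right-hand sides and their Lipschitz constants are bounded by $C/A+CAc_1$. Taking $A$ large and then $c_1$ small, we obtain a solution holomorphic in $(a,w)$.

The harmonic $e_\alpha$ is near, so every product contributing to $[\partial_\alpha V(u)]_{e_\alpha}$ has a far factor. This coefficient is thus $O(\Gamma^2\rho^3)$. By parity it is $a_\alpha$ times a holomorphic function of $(J,w)$ that vanishes at $J=0$. Moreover $D_\alpha(\omega_\alpha+w_\alpha)=-2w_\alpha[1+O(\Gamma\sigma)]$. By the Schwarz lemma, the fundamental equations take the form
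\[
w=\Phi(J,w),\qquad |\Phi|\le C\Gamma^2|J|\qquad(|J|\le\rho^2).
\]
The Schwarz lemma also gives $\|u'+u''\|\le2|J|/\rho$. Since $|\sin(j\cdot\Omega)|\le C$, equation \eqref{action} becomes
\[
I=J+\Psi(J,w),\qquad |\Psi|\le C\Gamma|J|\bigl(|w|+N|J|/\rho^2\bigr).
\]

For small $c_2,c_3$ we therefore have $|\Phi|\le\sigma/100$ and $|\Psi|\le J_*/100$ when $|J|\le4J_*$ and $|w|\le\sigma$. By Cauchy's estimates, the maps $w\mapsto\Phi$ and $(J,w)\mapsto(I-\Psi,\Phi)$ are contractions by a factor $1/2$ on $|J|\le2J_*$, $|w|\le\sigma/2$, in the variables $(J/J_*,w/\sigma)$. Here $|I|\le J_*$. Thus $w$ is holomorphic and bounded by $\sigma\le1/N$ on $|J|\le J_*$, and also as a function of $I$ on $|I|\le J_*$. Its homogeneous parts have norm at most $J_*^{-k}$, which is the first inequality.

The system with cutoff $N'$ obeys the same estimates on the same domains. The two functions $\Phi$ differ by $O(|a|^{N'+1})$, and the two functions $\Psi$ by $O(|a|^{N'+3})$. On $|J|\le2J_*$ we have $|J|/\rho^2\le1/(N\Gamma)$, so the Schwarz lemma yields
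\[
\frac{|\Phi^N-\Phi^{N'}|}{\sigma}+\frac{|\Psi^N-\Psi^{N'}|}{J_*}\le CN^{-(N'-1)/2}.
\]
The two fixed points $w$ then differ by at most $C\sigma N^{-(N'-1)/2}\le CN^{-N'/2}$. Cauchy's estimate gives the second inequality.
\end{proof}

The natural cutoff for the $k$th coefficient is
\begin{equation}
Q=\lceil k/\log k\rceil .
\end{equation}
For large $k$ we have $k/2\le Q\log Q\le2k$. We apply Lemma \ref{upper} with $N=tQ$ and $N'=N/2$, where $t$ runs over the powers of two with $tQ<4k$. Then $N^{-N'/2}\le e^{-tk/8}$. Summing the differences, we obtain for $|\Im\omega|\le1/(4k)$ and any power of two $M$
\begin{align}
\|b_k\|^{1/k}&\le C\Gamma^4Q\sum_{t\ge1}t\,e^{-t/8}K_{tQ},\label{sum}\\
\|b_k-b_k^{MQ}\|^{1/k}&\le C\Gamma^4Q\sum_{t>M}t\,e^{-t/8}K_{tQ}.\label{tail}
\end{align}
If $K_N\le CN^\tau$, inequality \eqref{sum} gives part (c) of the theorem.

Next define
\begin{equation}
h(\omega)=\frac1k\log\|b_k\|-(d+1)\log Q,\qquad h^\pm=\max(\pm h,0).
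\end{equation}
Each $r\cdot\omega$ with $r\neq0$ is uniformly distributed modulo $2\pi$. Hence $\mu\{K_N>xN^d\}\le C/x$, and so $\int K_N^{1/2}d\mu\le CN^{d/2}$. From \eqref{sum},
\[
h^+\le C+4\log\Gamma+2\sum_t\bigl(te^{-t/8}K_{tQ}/Q^d\bigr)^{1/2}.
\]
Integration gives
\begin{equation}\label{hplus}
\int h^+\,d\mu\le C,
\end{equation}
uniformly in $k$. The upper bound in \eqref{main} follows by Markov's inequality.

\section{Resonance Structure of the Tune Shift}

Let $r$ have positive integer entries, with $|r|\ge5$ and $r_d\ge2$, and let $N\ge3|r|$. Let $\omega^*$ be a real point lying on this resonance alone. By this we mean that, for $|j|\le N+1$, we have $j\cdot\omega^*\in2\pi\Z$ exactly when $j\in\Z r$.

The driving terms are built from harmonics with nonnegative entries. At $\omega=\omega^*$, put $U_0=0$ and let $U_{e_\gamma}$ be the $\gamma$th unit vector. Then define
\begin{equation}\label{drive}
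U^\alpha_j=-\frac{[\partial_\alpha V(U)]_j}{D_\alpha(j\cdot\omega^*)}\quad(2\le|j|\le|r|-2),\qquad
g_\alpha=\frac12[\partial_\alpha V(U)]_{r-e_\alpha}.
\end{equation}
None of these divisors vanishes. We write $g=g_d$, evaluate $T$ at $\omega^*$, and detune according to
\[
\omega=\omega^*+\zeta e_d,\qquad \delta=r_d\zeta .
\]

\begin{lemma}\label{pole}
Let $k\ge|r|$ and $m=k-|r|+3$. Then $\delta^mb_k^N$ is holomorphic at $\delta=0$, and its value there has norm at least $|g|^2\,|r\cdot Te_1|^{m-1}$.
\end{lemma}

\begin{proof}
We scale the amplitude and the detuning together, as is customary near a resonance \cite{BGSTT,BM}. The divisors that vanish at $\omega^*$ belong to the coefficients of
\[
v^\pm_\alpha(\varphi)=\sum_\ell u^\alpha_{\ell r\pm e_\alpha}e^{i\ell\varphi},\qquad v^-_\alpha(\varphi)=v^+_\alpha(-\varphi).
\]
The implicit function theorem expresses all other unknowns as holomorphic functions of these coefficients and of $w$ and $\delta$. With $v_{\alpha,\ell}=u^\alpha_{\ell r+e_\alpha}$, the remaining equations read
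\begin{equation}\label{red}
(w_\alpha+\ell\Delta)\,v_{\alpha,\ell}=F_{\alpha,\ell},\qquad \Delta=\delta+r\cdot w,
\end{equation}
where $F_{\alpha,\ell}=\frac12[\partial_\alpha V(u)]_{\ell r+e_\alpha}\,[1+O(|w|+|\delta|)]$.

Consider a monomial in $F_{\alpha,\ell}$ made of $s$ coefficients of $v^\pm$, with indices $\ell_1,\dots,\ell_s$. Its harmonics add up to $\ell r+e_\alpha$. Thus $(\ell-\sum\ell_i)r+e_\alpha$ is a signed sum of $s$ unit vectors, which gives two rules.
\begin{itemize}
\item If $\ell=\sum\ell_i$, then $s$ is odd. For $s=3$ the monomial comes from a product $v^+_\gamma v^-_\gamma v^+_\alpha$.
\item If $\ell\ne\sum\ell_i$, then $s\ge|r|-1$. Equality occurs only for monomials from $e^{-i\varphi}(v^-)^{r-e_\alpha}$.
\end{itemize}

Now replace $a,v,w$ by $\epsilon a,\epsilon v,\epsilon^2w$, put $\delta=\epsilon^2$, and divide \eqref{red} by $\epsilon^3$. The equations are holomorphic in $\epsilon$, and $\Delta=1+r\cdot w$. With $\kappa=\epsilon^{|r|-4}$, the leading terms of the two kinds are the $\ell$th Fourier coefficients of
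\begin{equation}\label{model}
\sum_\gamma T_{\alpha\gamma}v^+_\gamma v^-_\gamma v^+_\alpha
\qquad\text{and}\qquad
\kappa\,g_\alpha e^{-i\varphi}(v^-)^{r-e_\alpha}.
\end{equation}
The coefficients are $T$ and $g_\alpha$ because at $\omega^*$ a divisor depends only on its harmonic modulo $r$. We need \eqref{model} only for monomials with $|\ell_i|\le1$ and at most two nonzero indices. Their intermediate harmonics lie within the cutoff.

Let $w^0$ and $I^0$ be obtained by setting $v_{\alpha,\ell}=0$ for $\ell\ne0$ and discarding the corresponding equations. In the unscaled variables they are holomorphic in $(J,\delta)$, so they contribute no pole.

For small $a$ and $w$, the linearization at $\epsilon=0$ of the equations with $\ell\ne0$ is invertible, since at $a=w=0$ it is multiplication by $\ell$. It couples $\ell$ only to $-\ell$. The forcing is $O(\kappa)$ for $\ell=-1$ and $O(\epsilon\kappa)$ otherwise, and $\kappa^2=O(\epsilon\kappa)$. Therefore
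\[
v^+_\alpha=a_\alpha+\kappa\bigl(x_\alpha e^{-i\varphi}+y_\alpha e^{i\varphi}\bigr)+O(\epsilon\kappa).
\]
To leading order $w=TJ$, and the equations with $\ell=\pm1$ become
\[
\Delta y_\alpha=a_\alpha\sum_\gamma T_{\alpha\gamma}a_\gamma(x_\gamma+y_\gamma),\qquad
-\Delta x_\alpha=\Delta y_\alpha+g_\alpha a^{r-e_\alpha}.
\]
Their solution is
\begin{equation}\label{xy}
y_\alpha=-\frac{a_\alpha a^r}{\Delta^2}\sum_\gamma T_{\alpha\gamma}g_\gamma,\qquad
x_\alpha=-\frac{g_\alpha a^{r-e_\alpha}}{\Delta}-y_\alpha .
\end{equation}

In the equation with $\ell=0$, a monomial with exactly one nonzero index is of the second kind, and so carries an extra factor $\kappa$. After substitution this equation is divisible by $a_\alpha$, by parity. It gives $w=w^0+\kappa^2W+O(\epsilon\kappa^2)$, where
\begin{equation}\label{W}
a_\alpha W_\alpha=\sum_\gamma T_{\alpha\gamma}\bigl[a_\alpha(x_\gamma^2+y_\gamma^2)+a_\gamma(x_\gamma+y_\gamma)(x_\alpha+y_\alpha)\bigr]
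+g_\alpha\sum_\gamma x_\gamma\frac{\partial a^{r-e_\alpha}}{\partial a_\gamma}.
\end{equation}
In the action \eqref{action}, a monomial with exactly one nonzero index has degree at least $|r|$. The scaled action is therefore $I=I^0+\kappa^2\Lambda+O(\epsilon\kappa^2)$, with
\[
\Lambda_\alpha=x_\alpha^2+y_\alpha^2+r_\alpha\sum_\gamma(y_\gamma^2-x_\gamma^2).
\]
When $w$ is expressed through $I$, the function $W$ is thus replaced by $W-T\Lambda$.

The part of the scaled $w$ of degree $k$ in $J$ is $\epsilon^{2k-2}b_k^N$. It follows that $\delta^mb_k^N$ tends to the part of $W$ of degree $k$ as $\delta\to0$. Likewise $\delta^m\widehat b_k^N$ tends to the part of $W-T\Lambda$ of degree $k$.

For $d=1$, write $r=q$, $w=TJ$ and $\Delta=1+qw$. Equations \eqref{xy} and \eqref{W} give
\begin{align*}
W&=-g^2J^{q-2}\Bigl[\frac{q-1}{\Delta}-\frac{(q+1)w}{\Delta^2}+\frac{2w^2}{\Delta^3}-\frac{2w^3}{\Delta^4}\Bigr],\\
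W-T\Lambda&=-g^2J^{q-2}\Bigl[\frac{q-1}{\Delta}-\frac{2qw}{\Delta^2}+\frac{2qw^2}{\Delta^3}\Bigr].
\end{align*}
Each term in the brackets is a series in $-w$ with nonnegative coefficients. In both cases the coefficient of $J^k$ therefore has modulus at least $(q-1)g^2|qT|^{m-1}$.

For $d=2$ we extract the lowest power of $J_2$. By \eqref{xy},
\[
x_2=-\frac{g\,a_1^{r_1}a_2^{r_2-1}}{\Delta}+O(a_2^{r_2+1}),
\]
while $x_1,y_1,y_2$ are $O(a_2^{r_2})$. Hence $\Lambda=O(J_2^{r_2-1})$ and
\[
W_2=-\frac{(r_2-1)\,g^2J_1^{r_1}J_2^{r_2-2}}{1+(r\cdot Te_1)J_1}+O(J_2^{r_2-1}).
\]
The coefficient of $J_1^{k-r_2+2}J_2^{r_2-2}$ has modulus $(r_2-1)g^2|r\cdot Te_1|^{m-1}$. A coefficient cannot exceed the norm of the polynomial, so the lemma follows.
\end{proof}

\section{Strength of the Resonances}

The sextupole drives a high-order resonance only indirectly, and the terms of $g$ have varying signs. We now show that cancellations are seldom severe.

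For $d=1$ and $r=q\ge5$, let ${\cal C}_r$ consist of the points $2\pi p/q$ with $p$ coprime to $q$. For $d=2$ we consider the sum resonances with
\begin{equation}\label{cone}
\gcd(r_1,r_2)=1,\qquad r_2\ \text{even},\qquad r_2>2r_1>0,
\end{equation}
and let ${\cal C}_r$ be the closed curve $r\cdot\omega\in2\pi\Z$. In both cases ${\cal C}_r$ carries the uniform probability measure, with mean ${\sf E}_r$. For $d=2$ and $j\notin\Z r$, the phase $j\cdot\omega$ is uniformly distributed on ${\cal C}_r$.

\begin{lemma}\label{strength}
For these resonances, ${\sf E}_r\max(-\log|g|,0)\le C|r|\log|r|$.
\end{lemma}

\begin{proof}
Iteration of \eqref{drive} writes $g$ as a sum over at most $C^{|r|}$ binary trees. Each tree has $|r|-1$ leaves and $|r|-3$ internal lines, and each internal line carries one divisor. Hence $|g|\le(CK_{|r|-2})^{2|r|}$. On ${\cal C}_r$ we have $K_{|r|-2}\le q$ when $d=1$. When $d=2$, the probability that $K_{|r|-2}>x|r|^2$ is at most $C/x$. In both cases
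\[
{\sf E}_r\max(\log|g|,0)\le C|r|\log|r| .
\]
It remains to prove that ${\sf E}_r\log|g|\ge-C|r|\log|r|$.

\emph{One degree of freedom.} Put $E_j=2\cos\omega-2\cos j\omega$. Then $g=\frac12G\sin^{q-3}\omega$, where
\[
Y_1=1,\qquad Y_j=\frac1{E_j}\sum_{i=1}^{j-1}Y_iY_{j-i},\qquad G=\sum_{i=1}^{q-2}Y_iY_{q-1-i}.
\]
At $\omega=2\pi/q$ all the $E_j$ with $2\le j\le q-2$ are positive, so $G>0$.

In any one tree, the subtrees with exactly $j$ leaves are disjoint, and so $E_j$ occurs at most $q/j$ times. Thus
\[
G\prod_{j=2}^{q-2}E_j^{\lfloor q/j\rfloor}
\]
is a nonzero algebraic integer at $\omega=2\pi/q$. Its values on ${\cal C}_q$ are its Galois conjugates, and their product has modulus at least one. Since $|E_j|\le4$, this gives ${\sf E}_q\log|G|\ge-(\log4)\,q\log q$. Finally, $|\sin\omega|\ge2/q$ on ${\cal C}_q$.

\emph{Two degrees of freedom.} Parametrize ${\cal C}_r$ by
\[
e^{i\omega_1}=z^{r_2},\qquad e^{i\omega_2}=z^{-r_1},\qquad |z|=1 .
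\]
Then $e^{ij\cdot\omega}=z^{\chi(j)}$, where $\chi(j)=r_2j_1-r_1j_2$. The function $g$ is rational in $z$ and has no pole in $1<|z|<\infty$.

As $z\to\infty$, we have
\[
\frac1{D_1(j\cdot\omega)}\to
\begin{cases}-1/(2i),&|\chi(j)|<r_2,\\0,&|\chi(j)|>r_2,\end{cases}
\qquad
\frac1{D_2(j\cdot\omega)}\to
\begin{cases}1/(2i),&|\chi(j)|<r_1,\\0,&|\chi(j)|>r_1.\end{cases}
\]
Equality in these conditions would mean $j\pm e_\alpha\in\Z r$, which does not occur on an internal line. Hence $g(\infty)$ is finite, and Jensen's inequality gives ${\sf E}_r\log|g|\ge\log|g(\infty)|$.

On the lines that survive the limit, the recursion is
\[
U^1_j=\frac1{2i}\bigl[(U^1)^2-\beta(U^2)^2\bigr]_j,\qquad U^2_j=\frac\beta i\,[U^1U^2]_j ,
\]
and $g=-\beta[U^1U^2]_{r-e_2}$. A tree has $r_2-1$ vertical leaves and a vertical root. It therefore has exactly $(r_2-2)/2$ vertices at which two vertical lines merge into a horizontal one. All surviving trees thus have the same phase, and each contributes a modulus of at least $[\min(1,\beta)/2]^{|r|}$. It suffices to exhibit one of them.

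Join $r_2-2$ of the vertical leaves in pairs. Each pair gives a horizontal line with $\chi=-2r_1$, which survives by \eqref{cone}. Starting from one pair, build a horizontal chain. Attach another pair whenever the current $\chi$ is nonnegative, and a horizontal leaf, which has $\chi=r_2$, whenever it is negative. The running value stays in $[-2r_1,r_2)$, so every line survives.

The total over all pairs and horizontal leaves is $r_1r_2-(r_2-2)r_1=2r_1$, which lies in $(0,r_2)$. If the procedure stopped for lack of a pair while leaves remained, the total would be at least $r_2$. If it stopped for lack of a leaf, the total would be negative. Hence it uses all the pieces. Joining the chain to the last vertical leaf completes the tree, and so $\log|g(\infty)|\ge-C|r|$.
\end{proof}

\section{Growth of the Tune-Shift Coefficients}

We now pass from the poles to typical real tunes. Potential theory was applied to normal form coefficients in \cite{PM}, with a parameter of the perturbation as the complex variable. Here the variable is the tune. Fix a small $\eta>0$, let $k$ be large, and put
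\[
y=Q^{-d-1}.
\]
Constants may now depend on $\eta$. They do not depend on $k$, or on the cutoff factor $M$ below unless this is stated.

\paragraph{Choice of resonances.}
By \eqref{twist}, $T_{d1}$ is a nonzero rational function of the $e^{i\omega_\alpha}$. Choose a compact set ${\cal D}$ of measure greater than $1-\eta$ on which $\Gamma<\infty$ and $T_{d1}\ne0$. On a fixed complex neighborhood of ${\cal D}$ we have $\Gamma\le C$, $|T_{11}|\le C$ and $|T_{d1}|\ge c$.

For $d=1$, let ${\cal R}$ be the set of integers $q$ with $\eta Q\le q\le Q$. For $d=2$, let ${\cal R}$ be the set of vectors satisfying \eqref{cone} with $Q/2\le r_2\le Q$ and $r_1\le r_2/C_0$. If $C_0$ is large enough, then in both cases
\begin{equation}\label{nondeg}
|r\cdot Te_1|\ge c\,r_d\qquad(r\in{\cal R})
\end{equation}
near ${\cal D}$. By the positive density of coprime pairs, $cQ^d\le\#{\cal R}\le Q^d$.

There is a constant $L$ such that every $\omega$ outside a set of measure $2\eta$ can be written as
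\begin{equation}\label{cover}
\omega=\omega^*+\xi e_d,\qquad r\in{\cal R},\quad\omega^*\in{\cal C}_r,\quad|\xi|\le Ly .
\end{equation}
For $d=1$, Dirichlet's theorem gives a reduced fraction with $q\le Q$ and $|\omega-2\pi p/q|\le2\pi/(qQ)$. The fractions with $q<\eta Q$ account for measure at most $2\eta$. For $d=2$, count the vectors $r\in{\cal R}$ with $\dist{r\cdot\omega}\le L/(2Q^2)$. These events are pairwise independent, because distinct elements of ${\cal R}$ are linearly independent. The mean count is at least $cL$, so Chebyshev's inequality shows that the count vanishes on a set of measure at most $C/L$.

Call $\omega^*\in{\cal C}_r$ \emph{good} if
\begin{equation}\label{good}
|g(\omega^*)|\ge e^{-Ck},\qquad
\dist{j\cdot\omega^*}\ge\frac{c}{Q^d(1+|j|/Q)^3}\quad\text{for all }j\notin\Z r .
\end{equation}
The constants can be chosen so that a fraction at most $\eta/L$ of each ${\cal C}_r$ is not good. For the first condition, use Lemma \ref{strength}, Markov's inequality and $|r|\log|r|\le Ck$. The second is automatic for $d=1$. For $d=2$ it follows from the uniform distribution of $j\cdot\omega^*$, since $\sum_jQ^{-2}(1+|j|/Q)^{-3}\le C$.

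Each circle in the direction $e_d$ meets ${\cal C}_r$ in at most $Q$ points. The tunes attached by \eqref{cover} to points that are not good therefore have measure at most $Q^d(\eta/L)\,QLy=\eta$. Let ${\cal G}$ be the set of $\omega\in{\cal D}$ that have a representation \eqref{cover} with $\omega^*$ good. Then
\begin{equation}\label{G}
\mu({\cal G})\ge1-4\eta .
\end{equation}

\paragraph{A lower bound at a complex tune.}
Take $\omega\in{\cal G}$ and the associated good point $\omega^*$. Let $M\ge8$ be a power of two, and put
\[
N=MQ,\qquad\varrho=c'M^{-4}y .
\]
Consider the points $\omega^*+\zeta e_d$ with $|\zeta|\le\varrho$. If $j\notin\Z r$ and $|j|\le N+1$, then $|j_d\zeta|$ is at most half the lower bound in \eqref{good}, provided $c'$ is small. Hence $b_k^N$ has no pole in this disc other than $\zeta=0$.

On the circle $|\zeta|=\varrho$, the nonzero multiples of $r$ give divisors at least $r_d\varrho\ge cM^{-4}Q^{-d}$. Thus $K_N\le CM^4Q^d$ there. Define $h^N$ like $h$, with $b_k^N$ in place of $b_k$. Lemma \ref{upper} gives
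\begin{equation}\label{circle}
h^N\le C+5\log M\qquad(|\zeta|=\varrho).
\end{equation}

The function $\log\|\delta^mb_k^N\|$ is subharmonic in the disc. By Lemma \ref{pole}, together with \eqref{nondeg} and \eqref{good}, the mean of $\log\|b_k^N\|$ over the circle is at least
\[
2\log|g|+(m-1)\log\frac{|r\cdot Te_1|}{r_d}-\log r_d-m\log\varrho
\ \ge\ (d+1)k\log Q-Ck .
\]
Here we used $\varrho\le y$ and $(k-m)\log Q\le2Q\log Q\le4k$. The mean of $h^N$ is therefore at least $-C$.

The arcs on which $|\Im\zeta|\ge|\Re\zeta|$ make up half of the circle. In view of \eqref{circle}, they contain a point $\omega'=\omega^*+\zeta e_d$ at which
\begin{equation}\label{point}
\|b_k^N\|^{1/k}\ge cM^{-5}Q^{d+1}.
\end{equation}
By complex conjugation we may take $\Im\zeta>0$.

We next restore the discarded harmonics. The distance from a real number $x$ to the cone $|\Im\zeta|\ge|\Re\zeta|$ is $|x|/\sqrt2$. Hence $\dist{j\cdot\omega'}\ge\dist{j\cdot\omega^*}/\sqrt2$ for every $j$. For the nonzero multiples of $r$ we use instead $\dist{j\cdot\omega'}\ge r_d\Im\zeta$. Together these give $K_{tQ}(\omega')\le Ct^4Q^d$ for $t\ge M$. Since $\Im\zeta\le y\le1/(4k)$ for large $k$, inequality \eqref{tail} applies and yields
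\[
\|b_k-b_k^N\|^{1/k}\le CQ^{d+1}\sum_{t>M}t^5e^{-t/8}.
\]
Fix $M$ so large that this is less than half the right-hand side of \eqref{point}. From now on constants may depend on this $M$. We have shown that for each $\omega\in{\cal G}$ there is a point $\omega'$, differing from $\omega$ only in the last coordinate, such that
\begin{equation}\label{interior}
h(\omega')\ge-C,\qquad cy\le\Im\omega'_d\le y,\qquad|\Re\omega'_d-\omega_d|\le Cy .
\end{equation}

\paragraph{Return to real tunes.}
Regard $b_k$ as a function of $\omega_d$. If $d=2$, keep $\omega_1$ fixed; by \eqref{good}, $\omega_1/\pi$ is irrational. Then $b_k$ is rational in $e^{i\omega_d}$ and has no pole for $\Im\omega_d>0$.

It is also bounded as $\Im\omega_d\to+\infty$. Indeed, the recursion for \eqref{four} expresses its coefficients as polynomials in $\cot\omega_\alpha$ and in the ratios
\[
\frac{\sin\omega_\alpha}{\cos(j\cdot\omega)-\cos\omega_\alpha},\qquad
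\frac{\sin(j\cdot\omega)}{\cos(j\cdot\omega)-\cos\omega_\alpha},\qquad
\frac{\cos(j\cdot\omega)}{\cos(j\cdot\omega)-\cos\omega_\alpha},
\]
with $j\ne\pm e_\alpha$. These ratios are bounded, because the leading exponentials in the denominator cannot cancel. The same applies to \eqref{action}, and hence to $\widehat b_k$, after one factor $u_j^\gamma$ in each nonfundamental term is replaced by means of \eqref{four}.

Consequently, in the upper half-plane $h$ is bounded above by the Poisson integral ${\cal P}h$ of its real boundary values. Inequality \eqref{interior} then gives
\[
{\cal P}h^-(\omega')\le{\cal P}h^+(\omega')+C .
\]
The points $\omega'_d$ and $\omega_d+iy$ lie at a bounded hyperbolic distance from each other. Let ${\cal P}_y$ denote convolution in $\omega_d$ with the periodic Poisson kernel at height $y$. Harnack's inequality yields
\[
{\cal P}_yh^-(\omega)\le C\,{\cal P}_yh^+(\omega)+C\qquad(\omega\in{\cal G}).
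\]
The operator ${\cal P}_y$ preserves integrals, so \eqref{hplus} gives $\int_{\cal G}{\cal P}_yh^-\,d\mu\le C$.

Let ${\cal B}=\{h<-x\}$, where $x>0$. The function ${\cal P}_y1_{\cal B}$ is at most one and has integral $\mu({\cal B})$. By \eqref{G},
\[
\mu({\cal B})-4\eta\le\int_{\cal G}{\cal P}_y1_{\cal B}\,d\mu\le\frac Cx .
\]
Thus $\mu({\cal B})\le5\eta$ for a value of $x$ independent of $k$. Since $\eta$ is arbitrary, this proves the lower bound in \eqref{main} and completes part (a).

By part (a), the tunes for which the lower bound in \eqref{main} holds for infinitely many $k$ have measure at least $1-\eta$. The upper limit in part (b) is therefore at least $d+1$ almost everywhere. Almost every tune satisfies the hypothesis of part (c) for every $\tau>d$, which gives the opposite inequality. This completes the proof of the theorem. \qed

\section{Conclusions}

The fourth-order reduction of \cite{TD} has been extended to all orders and to coupled motion, and the growth of its coefficients has been bounded from both sides. The $k$th coefficient is governed by resonances of order about $k/\log k$. Such resonances lie at a distance of about $(\log k/k)^{d+1}$ from a typical working point, and they produce poles of order close to $k$. The law is the same for the RG amplitude and for the canonical action. It gives rigorous quantitative support to the mechanism proposed in \cite{STBG}. For $d=2$ the coupling resonances raise the exponent from two to three.

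The law also fixes the useful length of the series. For small $|J|$, put
\[
k_J=|J|^{-1/(d+1)}\log(1/|J|).
\]
By \eqref{main}, the size $\|b_k\|\,|J|^k$ of the term of order $k=\lfloor ck_J\rfloor$ is at most $e^{-c'k_J}$ for most tunes. For any prescribed order $k\ge k_0$, minimizing the lower bound in \eqref{main} over $k$ shows that this size is at least $e^{-Ck_J}$ for most tunes. No choice of order made independently of the tune can therefore improve on the scale $k_J$ in the exponent.

The constants in these estimates have not been evaluated, and the exceptional set in \eqref{main} depends on $k$. The lower bound concerns typical tunes. Whether it holds at a prescribed tune, such as the golden mean, is not decided by the present argument.

\end{document}
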